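\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{cite,hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{ques}[equation]{Question}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{obs}[equation]{Observation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Monochromatic Books with Large Spines via Spread Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{book} $B_n^{(k)}$ consists of $n$ copies of $K_{k+1}$ sharing a $K_k$. Conlon proved that its Ramsey number is $(1+o(1))2^kn$ for fixed $k$, which matches the lower bound from a random colouring. His proof needs $n$ to be of tower type, and a later proof by Conlon, Fox and Wigderson needs $n$ to be triply exponential. We show that a single exponential suffices, uniformly in $k$: the Ramsey number is within a factor $1\pm\eps$ of $2^kn$ whenever $n\geq\exp((k/\eps)^C)$, where $C$ is an absolute constant. Thus the random bound is asymptotically sharp for spines as large as a power of $\log n$. It follows that books with polynomially many pages are common up to a factor $(1-\eps)^n$. The main tools are a counting lemma of Kelley--Meka type and a regularity theorem for clique densities, both of which have parameters that are polynomial in the order of the clique. We also disprove a conjecture of Lee and Noel on disconnected common graphs.
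\end{abstract}

\section{Introduction}

Goodman~\cite{Goodman} showed that a random red/blue colouring of the edges of $K_N$ has asymptotically the fewest monochromatic triangles. A graph which can replace the triangle in this statement is called \emph{common}. Erd\H{o}s~\cite{Erdos62} expected all cliques to be common, and Burr and Rosta~\cite{BR} expected the same of all graphs. Counterexamples were found by Sidorenko~\cite{Sid} and Thomason~\cite{T89}, and it is now known that no graph containing $K_4$ is common~\cite{JST}. The property is delicate even for disjoint unions of triangles and edges, as shown by Lee and Noel~\cite{LN}.

There is, however, a local sense in which random colourings are optimal for cliques of every order. An \emph{extension} of a monochromatic $K_k$ is a vertex which forms a monochromatic $K_{k+1}$ with it. In a random colouring, each monochromatic $K_k$ has about $2^{-k}N$ extensions, and one can ask whether every colouring has a monochromatic $K_k$ with about this many. A $K_k$ together with $n$ extensions forms the \emph{book} $B_n^{(k)}$, with the $K_k$ as its \emph{spine} and the other vertices as its \emph{pages}. The question is therefore whether the Ramsey number $r(B_n^{(k)})$ is close to $2^kn$. It goes back to Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} and to Thomason~\cite{T82}, who conjectured an upper bound with leading term $2^kn$ for all $k$ and $n$.

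Conlon~\cite{Conlon} proved that $r(B_n^{(k)})=2^kn+o_k(n)$ for fixed $k$. To achieve a relative error $\eps$, his proof requires $n$ to be a tower whose height depends on $k$ and $1/\eps$. Conlon, Fox and Wigderson~\cite{CFW} reduced the error term to $O_k(n/(\log\log\log n)^{1/25})$. Both papers stress the importance of the quantitative problem, because applications to the Ramsey numbers of cliques need $k$ to grow with $n$. Books with large spines are central to the exponential improvement of Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS}, but their method does not yield the sharp number of pages. Our main result gives the sharp number for spines as large as a power of $\log N$.

Throughout, $k\geq2$ and $0<\eps\leq1/2$. The letter $C$ denotes an absolute constant which may differ between statements.

\begin{thm}
\label{th:main}
If $N\geq\exp((k/\eps)^C)$, then every $2$-colouring of the edges of $K_N$ contains a monochromatic $K_k$ with at least $(1-\eps)2^{-k}N$ extensions.
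\end{thm}

\begin{cor}
\label{cor:books}
If $n\geq\exp((k/\eps)^C)$, then
\[(1-\eps)2^kn\leq r(B_n^{(k)})\leq(1+\eps)2^kn.\]
\end{cor}

\begin{proof}
For the upper bound, apply Theorem~\ref{th:main} with $\eps/3$ and $N=\lfloor(1+\eps)2^kn\rfloor$. For the lower bound, colour $K_N$ randomly with $N=\lfloor(1-\eps)2^kn\rfloor$. By the Chernoff bound, a monochromatic $B_n^{(k)}$ appears with probability at most $2N^ke^{-\eps^2n/2}<1$.
\end{proof}

In particular, there is an absolute constant $c>0$ such that $r(B_n^{(k)})=(1+o(1))2^kn$ uniformly for $k\leq(\log n)^c$. We also get an inequality between the classical Ramsey numbers $R(s,t)$. For $k=2$, Walker~\cite{Walker} proved that $R(t,t)\leq4R(t-2,t)+2$, and the case of fixed $k$ follows from~\cite{Conlon}.

\begin{cor}
\label{cor:cliques}
If $t\geq(k/\eps)^C$, then $R(t,t)\leq(1+\eps)2^kR(t-k,t)$.
\end{cor}

\begin{proof}
Let $n=R(t-k,t)$. Then $n\geq2^{(t-k)/2}$ by~\cite{Erdos47}, and so Corollary~\ref{cor:books} applies. The pages of a monochromatic $B_n^{(k)}$ contain a $K_{t-k}$ in the colour of the book or a $K_t$ in the other colour.
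\end{proof}

To describe the consequence for Ramsey multiplicity, we use graph limits. A \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. For a graph $H$, let $t(H,W)$ be the expectation of $\prod_{uv\in E(H)}W(x_u,x_v)$ over independent uniform points $x_v\in[0,1]$. The \emph{Ramsey multiplicity constant} $c(H)$ is the infimum of $t(H,W)+t(H,1-W)$ over all $W$, and $H$ is common precisely when $c(H)=2^{1-e(H)}$. For $k\geq3$, books contain $K_4$ and so they are uncommon. Nevertheless, the random colouring is asymptotically optimal per page as soon as there are polynomially many pages.

\begin{thm}
\label{th:mult}
If $n\geq(k/\eps)^C$, then $(1-\eps)^n2^{-kn}\leq c(B_n^{(k)})\leq2^{-kn}$.
\end{thm}

These results rest on a regularity theorem for cliques. All of our measures are on finite sets and, unless stated otherwise, they are probability measures. A \emph{box} of length $j$ in a graph $G$ is a sequence $\vec\mu=(\mu_1,\dots,\mu_j)$ of measures on $V(G)$. Its \emph{clique density} $\kappa(\vec\mu)$ is the probability that independent vertices $x_i\sim\mu_i$ are pairwise adjacent. We write $\vec\lambda\leq M\vec\mu$ if $\lambda_i(x)\leq M\mu_i(x)$ for all $i$ and $x$. For example, this holds if each $\lambda_i$ is obtained by conditioning $\mu_i$ on a set of measure at least $1/M$. Say that $\vec\mu$ is \emph{$T$-regular} if
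\[|\kappa(\vec\lambda)-\kappa(\vec\mu)|\leq\kappa(\vec\mu)/T\quad\text{for every box }\vec\lambda\leq T\vec\mu.\]
From now on, $T$ always denotes an integer with $T\geq10^8$. No attempt is made to optimize the exponents.

\begin{thm}
\label{th:regular}
Let $\vec\mu$ be a box of length at most $T$ with $\kappa(\vec\mu)\geq e^{-T}$. Then there is a $T$-regular box $\vec\nu\leq\exp(2T^{188})\vec\mu$ with $\kappa(\vec\nu)\geq\kappa(\vec\mu)$.
\end{thm}

The error here is multiplicative, although the clique density may be exponentially small. To get such a conclusion from an additive result, such as the cylinder regularity lemma~\cite{DLR}, one would take an exponentially small regularity parameter and incur a doubly exponential loss.

The proof of Theorem~\ref{th:regular} uses the sifting and positivity arguments of Kelley and Meka~\cite{KM}. These were adapted to graphs by Kelley, Lovett and Meka~\cite{KLM} and used to decompose graphs in~\cite{AFKLM}. The closest earlier result to our counting lemma is due to Filmus, Hatami, Hosseini and Kelman~\cite{FHHK}, who count a fixed graph $F$ under a spreadness and minimum degree assumption, with constants depending on $F$. We need the dependence on $F$ to be polynomial, and we give a self-contained proof of such a version. In deducing Theorem~\ref{th:main}, we follow Conlon's strategy~\cite{Conlon} of comparing red cliques across $k$ sets with blue cliques inside them.

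The counting lemma is proved in Section~\ref{sec:count}. In Section~\ref{sec:regular}, we apply it to the two-vertex marginals of a random clique in order to prove Theorem~\ref{th:regular}. Section~\ref{sec:books} contains the proofs of Theorems~\ref{th:main} and~\ref{th:mult}. In the last section, we pose an open problem and give the counterexample to the conjecture of Lee and Noel.

\section{A Counting Lemma for Spread Kernels}
\label{sec:count}

A \emph{kernel} between probability spaces $(X,\mu)$ and $(Y,\nu)$ is a function $K:X\times Y\to[0,\infty)$. For measures $\lambda$ on $X$ and $\lambda'$ on $Y$, let $K(\lambda,\lambda')$ be the expectation of $K$ under $\lambda\times\lambda'$. The \emph{mean} of $K$ is $K(\mu,\nu)$.

\begin{defn}
The kernel $K$ is \emph{$L$-spread} if $K(\lambda,\lambda')\leq1$ for all measures $\lambda\leq e^L\mu$ and $\lambda'\leq e^L\nu$.
\end{defn}

In this section, $F$ is a simple graph. Each vertex $i$ carries a probability space $(V_i,\mu_i)$, and each edge $ij$ carries a kernel $K_{ij}$ between the corresponding spaces. Expectations are over independent $x_i\sim\mu_i$, and $K_{ij}$ also stands for $K_{ij}(x_i,x_j)$. Our goal is the following lower bound.

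\begin{thm}
\label{th:count}
Suppose that $F$ has at most $T$ vertices and that every $K_{ij}$ is $T^{12}$-spread, is bounded by $e^T$ and has mean at least $1-1/T$. Then
\[\E\prod_{ij\in E(F)}K_{ij}\geq1-\frac{17e(F)}{T}.\]
\end{thm}

We begin with the matching upper bound, which is much easier; compare~\cite{KLM,FHHK}.

\begin{obs}
\label{obs:product}
Let $K\leq e^T$ be $L$-spread, and let $f,g\geq0$ satisfy $\max f\cdot\max g\leq e^S$. Then
\[\E[f(x)K(x,y)g(y)]\leq\E f\cdot\E g+e^{S+T-L}.\]
\end{obs}

\begin{proof}
If $\E f>e^{-L}\max f$ and $\E g>e^{-L}\max g$, apply the definition to $f\mu/\E f$ and $g\nu/\E g$. Otherwise, the left side is at most $e^T\E f\cdot\E g\leq e^{S+T-L}$.
\end{proof}

\begin{lem}
\label{lem:upper}
Suppose that $F$ has $m$ edges and that every $K_{ij}$ is $L$-spread and bounded by $e^T$. Let $\phi:\prod_iV_i\to[0,e^S]$ depend only on the coordinates in an independent set of $F$. Then
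\[\E\Big[\phi\prod_{ij\in E(F)}K_{ij}\Big]\leq\E\phi+me^{S+mT-L}.\]
\end{lem}

\begin{proof}
Pick an edge $ij$ and fix all variables other than $x_i$ and $x_j$. The product of $\phi$ and the remaining kernels has the form $f(x_i)g(x_j)$ and is at most $e^{S+(m-1)T}$. By Observation~\ref{obs:product}, we can remove $K_{ij}$ at an additive cost of $e^{S+mT-L}$. Remove all of the edges in this way.
\end{proof}

For the lower bound, we group vertices into clusters. Let $\Omega$ be a finite probability space, and let $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ be the inner product and norm of $L^2(\Omega)$. Suppose that each $x\in X$ is assigned a vector $a_x\in L^2(\Omega)$, and write $a_\lambda=\E_{x\sim\lambda}a_x$. For the rest of the section, let $q=2T$.

\begin{defn}
A measure $\lambda$ on $X$ is a \emph{cluster} with \emph{centre} $c\in L^2(\Omega)$ if $\|c\|\leq3$ and, for independent $x,x'\sim\lambda$,
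\[\big(\E\ip{a_x-c}{a_{x'}-c}^q\big)^{1/q}\leq10^4T^{-3}.\]
\end{defn}

\begin{lem}
\label{lem:cluster}
Suppose that every $a_x$ takes values in $[1,e^{T^3}]$ and that $\|a_\lambda\|\leq3$ for all $\lambda\leq e^{T^{11}}\mu$. Then there is a cluster $\lambda\leq e^{T^{11}}\mu$.
\end{lem}

\begin{proof}
Let $\eta=T^{-3}$ and $p=q/\eta=2T^4$. For integers $0\leq i\leq2/\eta$, define
\[M(i):=\max\{\|a_\lambda\|:\lambda\leq e^{3iT^7}\mu\}.\]
These numbers lie in $[1,3]$, and so $M(i+1)\leq M(i)+\eta$ for some $i<2/\eta$. Let $\lambda_0$ attain $m:=M(i)$, and put
\[u=a_{\lambda_0}/m,\qquad s_x=\ip{a_x}{u},\qquad m_0=m-\eta.\]
The mean of $s_x$ under $\lambda_0$ is $m$, and $s_x\leq e^{T^3}$. Hence the set $\{x:s_x\geq m_0\}$ has $\lambda_0$-measure at least $\eta e^{-T^3}$. Let $\lambda$ be $\lambda_0$ conditioned on this set. Every measure $\lambda'\leq e^{pT^3}\lambda$ satisfies $\lambda'\leq e^{3T^7}\lambda_0$, and so
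\begin{equation}
\label{eq:noincrement}
\|a_{\lambda'}\|\leq m+\eta\quad\text{whenever }\lambda'\leq e^{pT^3}\lambda.
\end{equation}

Let $x,x'\sim\lambda$ be independent. For $0\leq j<p$ and $\omega\in\Omega^j$, the function $f_\omega(x)=\prod_{t=1}^ja_x(\omega_t)$ takes values in $[1,e^{pT^3}]$. Applying \eqref{eq:noincrement} to the measure proportional to $f_\omega\lambda$, we get
\begin{align*}
\E\ip{a_x}{a_{x'}}^{j+1}&=\E_\omega\big\|\E_xf_\omega(x)a_x\big\|^2\\
&\leq(m+\eta)^2\,\E_\omega\big(\E_xf_\omega(x)\big)^2=(m+\eta)^2\,\E\ip{a_x}{a_{x'}}^j.
\end{align*}
Since $m+\eta\leq(1+3\eta)m_0$, it follows that
\begin{equation}
\label{eq:sift}
\E\ip{a_x}{a_{x'}}^p\leq(m+\eta)^{2p}\leq e^{6q}m_0^{2p}.
\end{equation}

Now write $a_x=s_xu+r_x$, where $r_x$ is orthogonal to $u$. Then
\[\E\ip{a_x}{a_{x'}}^p=\sum_{j=0}^p\binom pj\E\big[(s_xs_{x'})^{p-j}\ip{r_x}{r_{x'}}^j\big].\]
The $j$th expectation is the squared norm of the tensor $\E[s_x^{p-j}r_x^{\otimes j}]$. So every term is non-negative, and each one separately obeys the bound in \eqref{eq:sift}. We have $s_x\geq m_0$ on the support of $\lambda$, the number $q$ is even, and $\binom pq\geq\eta^{-q}$. Thus the term $j=q$ gives
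\[\big(\E\ip{r_x}{r_{x'}}^q\big)^{1/q}\leq e^6m_0^2\eta\leq9e^6\eta.\]
The term $j=0$ gives $\E s_x^p\leq e^{3q}m_0^p$. Put $\sigma_x=s_x-m_0\geq0$. As $s_x^p\geq\binom pqm_0^{p-q}\sigma_x^q$, we obtain $(\E\sigma_x^q)^{1/q}\leq3e^3\eta$. Finally, for $c=m_0u$,
\[\ip{a_x-c}{a_{x'}-c}=\sigma_x\sigma_{x'}+\ip{r_x}{r_{x'}},\]
which has $L^q$ norm at most $9e^6(\eta^2+\eta)\leq10^4\eta$.
\end{proof}

\begin{cor}
\label{cor:decompose}
Suppose that every $a_x$ takes values in $[1,e^{T^3}]$ and that $\|a_\lambda\|\leq3$ for all $\lambda\leq e^{2T^{11}}\mu$. Then $\mu$ is a finite non-negative combination of clusters $\lambda\leq e^{2T^{11}}\mu$, plus a non-negative remainder of mass at most $e^{-T^4}$.
\end{cor}

\begin{proof}
Start with the remainder $\rho=\mu$. While its mass $|\rho|$ exceeds $e^{-T^4}$, apply Lemma~\ref{lem:cluster} to $\rho/|\rho|\leq e^{T^4}\mu$, and subtract $e^{-T^{11}}|\rho|$ times the resulting cluster. The mass decreases by a fixed factor at each step, so the process ends.
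\end{proof}

The next lemma bounds the loss caused by inserting one kernel. The bound does not involve the losses caused by the other kernels. This is why the errors in Theorem~\ref{th:count} add up, instead of growing by a constant factor with each vertex or edge.

\begin{lem}
\label{lem:edge}
Under the hypotheses of Theorem~\ref{th:count}, every edge $e$ of $F$ satisfies
\[\E\Big[(1-K_e)\prod_{e'\in E(F)\setminus\{e\}}K_{e'}\Big]\leq\frac{17}{T}.\]
\end{lem}

\begin{proof}
Say that $e=12$, and write $K=K_{12}$. Let $\Omega=\prod_{i\neq1,2}V_i$ with the product measure. Let $w:\Omega\to[0,\infty)$ be the product of the kernels on the edges which avoid both $1$ and $2$. For $x\in V_1$ and $y\in V_2$, define functions on $\Omega$ by
\[A_x=\sqrt w\prod_{1i\in E(F),\ i\neq2}K_{1i}(x,x_i),\qquad B_y=\sqrt w\prod_{2i\in E(F),\ i\neq1}K_{2i}(y,x_i).\]
With $\Gamma(x,y)=\ip{A_x}{B_y}$, the quantity to be bounded is $\E[(1-K)\Gamma]$.

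Let $\lambda=g\mu_1$ be a measure with $g\leq e^{2T^{11}}$. Then $\|A_\lambda\|^2$ is an expectation of the kind in Lemma~\ref{lem:upper}. The graph is obtained from $F$ by deleting $2$ and adding a non-adjacent twin $1'$ of $1$, and $\phi=g(x_1)g(x_{1'})$. Hence
\[\|A_\lambda\|^2\leq1+T^2\exp(4T^{11}+T^3-T^{12})\leq2.\]
So Corollary~\ref{cor:decompose} applies to $\mu_1$ and the functions $A_x+1$. In the same way, it applies to $\mu_2$ and the functions $B_y+1$.

Fix a cluster $\lambda$ from the first decomposition and a cluster $\lambda'$ from the second. Write their centres as $c+1$ and $d+1$, so that $\|c\|,\|d\|\leq4$. For any vectors $\alpha_x,\beta_y$ and independent $x,x'\sim\lambda$ and $y,y'\sim\lambda'$, the Cauchy--Schwarz Inequality gives
\[\E\ip{\alpha_x}{\beta_y}^q=\ip{\E\alpha_x^{\otimes q}}{\E\beta_y^{\otimes q}}\leq\big(\E\ip{\alpha_x}{\alpha_{x'}}^q\big)^{1/2}\big(\E\ip{\beta_y}{\beta_{y'}}^q\big)^{1/2}.\]
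Apply this to each term on the right side of
\[\Gamma(x,y)-\ip cd=\ip{A_x-c}{d}+\ip{c}{B_y-d}+\ip{A_x-c}{B_y-d}.\]
It shows that $\Gamma-\ip cd$ has norm at most $800T^{-3/2}+10^4T^{-3}\leq10^3T^{-3/2}$ in $L^q(\lambda\times\lambda')$.

Since $K$ is spread, $K(\lambda,\lambda')\leq1$. Together with $K\leq e^T$, this implies that $K$ has norm at most $e^{T/q}<2$ in $L^{q/(q-1)}(\lambda\times\lambda')$. By H\"older's Inequality,
\[\E_{\lambda\times\lambda'}[(1-K)(\Gamma-16)]\leq(\ip cd-16)\big(1-K(\lambda,\lambda')\big)+3000T^{-3/2}\leq3000T^{-3/2},\]
where the last step uses $\ip cd\leq16$. Now sum over all pairs of clusters with their weights. The part of $\mu_1\times\mu_2$ which is left over has mass at most $2e^{-T^4}$, and $|(1-K)(\Gamma-16)|\leq e^{2T^3}$ everywhere. Therefore $\E[(1-K)(\Gamma-16)]\leq1/T$. The lemma follows because $\E[1-K]\leq1/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
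List the edges as $e_1,\dots,e_m$. Then
\[1-\E\prod_{t=1}^mK_{e_t}=\sum_{t=1}^m\E\Big[(1-K_{e_t})\prod_{s<t}K_{e_s}\Big].\]
To bound the $t$th term, apply Lemma~\ref{lem:edge} to the subgraph with edges $e_1,\dots,e_t$.
\end{proof}

\section{Finding a Regular Box}
\label{sec:regular}

In this section, we prove Theorem~\ref{th:regular}. Let $\delta=T^{-17}$ and $L=T^{170}$. The main point is that, if the clique density of a box cannot be increased by passing to a much smaller box, then it cannot be decreased by passing to a moderately smaller one.

\begin{prop}
\label{prop:stable}
Let $\vec\mu$ be a box of length $j\leq T$ with $\kappa(\vec\mu)\geq e^{-T}$. If
\begin{equation}
\label{eq:stable}
\kappa(\vec\lambda)\leq(1+\delta)\kappa(\vec\mu)\quad\text{for every box }\vec\lambda\leq e^L\vec\mu,
\end{equation}
then $\vec\mu$ is $T$-regular.
\end{prop}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{th:regular}]
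While \eqref{eq:stable} fails, replace the current box by a box $\vec\lambda$ which witnesses the failure. Each step multiplies the clique density by at least $e^{\delta/2}$, so there are at most $2T/\delta=2T^{18}$ steps. The final box is at most $\exp(2T^{18}L)$ times the original one, and it is $T$-regular by Proposition~\ref{prop:stable}.
\end{proof}

Condition \eqref{eq:stable} need not make the graph itself spread between $\mu_a$ and $\mu_b$, since many of its edges may lie in no clique. We therefore weight each edge by the cliques that contain it.

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Put $\kappa=\kappa(\vec\mu)$ and $P=\log(1/\kappa)$. For $1\leq a<b\leq j$, fix $x_a=x$ and $x_b=y$, draw the other $x_i$ independently from $\mu_i$, and define
\[K_{ab}(x,y):=\frac{\mathbb P(x_1,\dots,x_j\text{ are pairwise adjacent})}{(1+\delta)\kappa}.\]
This kernel vanishes unless $xy$ is an edge. It is bounded by $e^T$, it has mean $1/(1+\delta)$, and it is $L$-spread by \eqref{eq:stable}. Let
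\[\psi_{ab}:=\log(K_{ab}+e^{-T}),\qquad\Phi(\vec\lambda):=\sum_{a<b}\E_{\lambda_a\times\lambda_b}[K_{ab}\psi_{ab}],\]
and note that $|\psi_{ab}|\leq2T$. We compare $\Phi(\vec\lambda)$ with $\log(1/\kappa(\vec\lambda))$.

\begin{claim}
\label{claim:lower}
If $\vec\lambda\leq T\vec\mu$, then $\log(1/\kappa(\vec\lambda))\leq\Phi(\vec\lambda)+T^{-7}$.
\end{claim}

\begin{proof}
Write $\lambda_i=g_i\mu_i$ with $0\leq g_i\leq T$. We have
\[T^2-g_a(x)g_b(y)=(T-g_a(x))T+g_a(x)(T-g_b(y)).\]
Applying Observation~\ref{obs:product} to the two products on the right gives
\[1-K_{ab}(\lambda_a,\lambda_b)\leq T^2\big(1-K_{ab}(\mu_a,\mu_b)\big)+2e^{2T-L}\leq T^{-14}.\]
In the rest of the proof of the claim, $\E$ refers to the measures $\lambda_i$. With respect to these, each $K_{ab}$ is $T^{169}$-spread. Let $s=T^{-11}$ and $Z=\E\prod_{a<b}K_{ab}$. Theorem~\ref{th:count}, with $T^{14}$ in place of $T$, gives $Z\geq1-s$. Lemma~\ref{lem:upper} gives $Z\leq1+s$.

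Let $Q$ be the measure with density $Z^{-1}\prod_{a<b}K_{ab}$ relative to $\lambda_1\times\cdots\times\lambda_j$. It is supported on cliques, so Jensen's Inequality yields
\[\kappa(\vec\lambda)\geq\E_Q\frac{Z}{\prod_{a<b}K_{ab}}\geq Z\exp\Big(-\sum_{a<b}\E_Q\psi_{ab}\Big).\]
It remains to estimate the marginal of $Q$ on $(x_a,x_b)$. Its density is $\rho/Z$, where $\rho$ is the conditional expectation of the product of all the kernels given $x_a$ and $x_b$. Apply Lemma~\ref{lem:upper} to the complete graph minus the edge $ab$, with $\phi=K_{ab}\mathbf 1_{\{\rho>K_{ab}\}}$. This gives $\E(\rho-K_{ab})_+\leq s$. Also, $\E(K_{ab}-\rho)\leq1-Z\leq s$. Hence $\E|\rho-K_{ab}|\leq3s$ and $\E|\rho/Z-K_{ab}|\leq4s$. It follows that $\E_Q\psi_{ab}\leq\E[K_{ab}\psi_{ab}]+8Ts$. Summing over the pairs $a<b$, we get
\[\log(1/\kappa(\vec\lambda))\leq\Phi(\vec\lambda)+4T^3s+2s\leq\Phi(\vec\lambda)+T^{-7}.\qedhere\]
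\end{proof}

\begin{claim}
\label{claim:upper}
$\Phi(\vec\mu)\leq P+T^{-7}$.
\end{claim}

\begin{proof}
Let $\pi$ be $\mu_1\times\cdots\times\mu_j$ conditioned on forming a clique. Its marginal on $(x_a,x_b)$ has density $(1+\delta)K_{ab}$ relative to $\mu_a\times\mu_b$. By Jensen's Inequality,
\[(1+\delta)\Phi(\vec\mu)=\E_\pi\sum_{a<b}\psi_{ab}\leq\log\E_\pi\prod_{a<b}(K_{ab}+e^{-T})\leq P+\log\E_{\mu_1\times\cdots\times\mu_j}\prod_{a<b}(K_{ab}+e^{-T}).\]
The kernels $(K_{ab}+e^{-T})/(1+e^{-T})$ are $L$-spread and bounded by $e^T$. By Lemma~\ref{lem:upper}, the last logarithm is at most $T^2e^{-T}+T^2e^{T^3-L}\leq T^{-7}$. Since $P\geq0$, the claim follows.
\end{proof}

By Claim~\ref{claim:lower} and \eqref{eq:stable},
\begin{equation}
\label{eq:nearmin}
\Phi(\vec\lambda)\geq P-2T^{-7}\quad\text{for every box }\vec\lambda\leq T\vec\mu.
\end{equation}
Thus $\vec\mu$ nearly minimizes $\Phi$. We finish by showing that, because $\Phi$ has degree two, this forces it to be nearly constant.

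Fix a box $\vec\lambda\leq T\vec\mu$. For $y\in\mathbb R^j$, let $\vec\mu^{\,y}$ be the sequence of signed measures $\mu_i+y_i(\lambda_i-\mu_i)/T$, and put
\[h(y):=\Phi(\vec\mu^{\,y})-P+2T^{-7}.\]
This is a multilinear polynomial of degree at most two. For $y\in\{-1,1\}^j$, the sequence $\vec\mu^{\,y}$ is a box with $\vec\mu^{\,y}\leq2\vec\mu$, and so $h(y)\geq0$ by \eqref{eq:nearmin}. The average of $h$ over $\{-1,1\}^j$ is $h(0)$, which is at most $3T^{-7}$ by Claim~\ref{claim:upper}. Each coefficient of $h$ is the average of $h$ times a $\pm1$-valued function, so it too has absolute value at most $3T^{-7}$. Therefore
\[h(T,\dots,T)\leq3T^{-7}\left(1+jT+\binom j2T^2\right)\leq3T^{-3}.\]
At $y=(T,\dots,T)$, we have $\vec\mu^{\,y}=\vec\lambda$. Claim~\ref{claim:lower} now gives $\log(1/\kappa(\vec\lambda))\leq P+3T^{-3}$, and hence $\kappa(\vec\lambda)\geq(1-1/T)\kappa$. The bound $\kappa(\vec\lambda)\leq(1+1/T)\kappa$ follows from \eqref{eq:stable}.
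\end{proof}

\section{Matching the Random Construction}
\label{sec:books}

We now turn to books. We need the following elementary inequality.

\begin{lem}[Conlon~{\cite[Lemma~8]{Conlon}}; see also~\cite{CFW}]
\label{lem:conlon}
For all $r_1,\dots,r_k\in[0,1]$,
\[\prod_{i=1}^kr_i+\frac1k\sum_{i=1}^k(1-r_i)^k\geq2^{1-k}.\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $T=\max\{10^8,\lceil4k^3/\eps\rceil\}$. Since $k/\eps\geq4$, a suitable choice of $C$ ensures that $N\geq\exp(T^{190})$. Suppose, for a contradiction, that every monochromatic $K_k$ has fewer than $(1-\eps)2^{-k}N$ extensions. Below, $z$ is a uniformly random vertex of $K_N$, and $\|f\|_k=(\E_z|f(z)|^k)^{1/k}$.

\begin{claim}
\label{claim:clique}
Let $I$ be a monochromatic $K_T$. Let $y_I(z)$ be the proportion of vertices of $I$ which are equal to $z$ or are joined to $z$ in the colour of $I$. Then $\|y_I\|_k\leq1/2-\eps/(4k)$.
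\end{claim}

\begin{proof}
Let $d(z)$ be the number of vertices of $I$ joined to $z$ in the colour of $I$. Counting extensions of the $k$-subsets of $I$, we see that
\[\E_z\left(\frac{(d(z)-k+1)_+}{T}\right)^k\leq\E_z\binom{d(z)}k\Big/\binom Tk\leq(1-\eps)2^{-k}.\]
Since $y_I\leq(d+1)/T\leq(d-k+1)_+/T+k/T$, the triangle inequality gives
\[\|y_I\|_k\leq\frac{(1-\eps)^{1/k}}2+\frac kT\leq\frac12-\frac\eps{2k}+\frac\eps{4k}.\qedhere\]
\end{proof}

By swapping the colours if necessary, we may assume that the set $X$ of vertices of red degree at least $(N-1)/2$ has size at least $N/2$. A red $K_T$ on a set $I\subseteq X$ would satisfy $\|y_I\|_k\geq\E_zy_I(z)>1/2$, contrary to Claim~\ref{claim:clique}. As $R(T,T)\leq4^T$, every set of $4^T$ vertices of $X$ therefore contains a blue $K_T$.

Let $\xi$ be the uniform measure on $X$. For a measure $\lambda$, let $r_\lambda(z)$ be the $\lambda$-measure of the red neighbourhood of $z$.

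\begin{claim}
\label{claim:profile}
If $\lambda\leq\exp(2kT^{188})\xi$, then $\E_z(1-r_\lambda(z))^k\leq2^{-k}$.
\end{claim}

\begin{proof}
By the lower bound on $N$, each vertex has $\lambda$-measure at most $4^{-T}/T$. While the support has at least $4^T$ vertices, choose a blue $K_T$ in it, and subtract the largest multiple of the uniform measure on this clique that leaves all masses non-negative. The support shrinks at every step, and the final remainder has mass at most $1/T$. Hence
\[0\leq1-r_\lambda\leq\sum_Iw_Iy_I+\frac1T\]
for some blue cliques $I$ and weights $w_I\geq0$ of sum at most one. By Claim~\ref{claim:clique} and the triangle inequality, $\|1-r_\lambda\|_k\leq1/2$.
\end{proof}

All boxes below are in the red graph. Given a $T$-regular box $\vec\mu$ of length $j$, call a vertex $z$ \emph{good} if $r_{\mu_i}(z)\geq1/T$ for all $i$. If $z$ is good, then conditioning each $\mu_i$ on the red neighbourhood of $z$ yields a box which is at most $T\vec\mu$. So, for fixed good $z$ and independent $x_i\sim\mu_i$,
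\begin{equation}
\label{eq:extend}
\mathbb P(x_1,\dots,x_j,z\text{ form a red }K_{j+1})\geq(1-1/T)\,\kappa(\vec\mu)\prod_{i=1}^jr_{\mu_i}(z).
\end{equation}

\begin{claim}
\label{claim:build}
For $1\leq j\leq k$, there is a $T$-regular box $\vec\mu$ of length $j$ such that $\kappa(\vec\mu)\geq T^{-j^2}$ and $\mu_i\leq\exp(2jT^{188})\xi$ for all $i$.
\end{claim}

\begin{proof}
For $j=1$, take $\mu_1=\xi$. Suppose that we have such a box for some $j\leq k-1$. By Claim~\ref{claim:profile} and Markov's Inequality, the proportion of vertices which are not good is at most
\[(k-1)2^{-k}(1-1/T)^{-k}\leq\frac14\cdot\frac43=\frac13.\]
Since $|X|\geq N/2$, at least a third of the vertices of $X$ are good. By \eqref{eq:extend},
\[\kappa(\mu_1,\dots,\mu_j,\xi)\geq\frac13(1-1/T)\,T^{-j^2}T^{-j}\geq T^{-(j+1)^2}.\]
This is at least $e^{-T}$, because $k^2\log T\leq T^{2/3}\log T\leq T$. Applying Theorem~\ref{th:regular} to the box $(\mu_1,\dots,\mu_j,\xi)$ completes the induction.
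\end{proof}

Take the box of length $k$ from Claim~\ref{claim:build}, and write $r_i=r_{\mu_i}$. For every vertex $z$,
\[\mathbf 1_{\{z\text{ is good}\}}\prod_{i=1}^kr_i(z)+\frac1k\sum_{i=1}^k(1-r_i(z))^k\geq(1-k/T)2^{1-k}.\]
For good $z$, this follows from Lemma~\ref{lem:conlon}. For any other $z$, one term of the sum is at least $1-k/T$, and $1/k\geq2^{1-k}$. Averaging over $z$ and using Claim~\ref{claim:profile}, we get
\[\E_z\Big[\mathbf 1_{\{z\text{ is good}\}}\prod_{i=1}^kr_i(z)\Big]\geq(1-2k/T)2^{-k}.\]
Now draw $x_1,\dots,x_k$ from the box, conditioned on forming a red $K_k$. By \eqref{eq:extend}, the expected number of extensions of this clique is at least
\[(1-1/T)(1-2k/T)2^{-k}N\geq(1-\eps)2^{-k}N.\]
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mult}]
Write $B=B_n^{(k)}$. The upper bound comes from the constant graphon $1/2$, since $e(B)\geq kn+1$. For the lower bound, let $C_0$ be the constant in Theorem~\ref{th:main} and put
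\[N=\left\lceil\max\left\{\exp\big((4k/\eps)^{C_0}\big),\ 2^{k+2}n/\eps\right\}\right\rceil.\]
Given a graphon $W$, sample independent uniform points $x_1,\dots,x_N\in[0,1]$. Independently colour each pair $ij$ red with probability $W(x_i,x_j)$, and blue otherwise. The expected number of monochromatic labelled copies of $B$ is at most $N^{n+k}(t(B,W)+t(B,1-W))$. On the other hand, by Theorem~\ref{th:main} with $\eps/4$, every outcome contains at least
\[\big((1-\eps/4)2^{-k}N-n\big)^n\geq\big((1-\eps/2)2^{-k}N\big)^n\]
such copies. Hence $c(B)\geq N^{-k}(1-\eps/2)^n2^{-kn}$. If $n\geq(k/\eps)^C$ for a large enough absolute constant $C$, then $k\log N\leq\eps n/2$. In this case $N^{-k}\geq(1-\eps/2)^n$, and the result follows.
\end{proof}

\section{Conclusion}

The exponent $C$ in Theorem~\ref{th:main} is large. In particular, we do not reach the range in which $k$ is linear in $\log N$, and Corollary~\ref{cor:cliques} does not improve the best known upper bound on $R(t,t)$. It is natural to ask whether the random colouring remains optimal in that range.

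\begin{ques}
For each $\eps>0$, is there a constant $C(\eps)$ such that $r(B_n^{(k)})\leq(1+\eps)2^kn$ whenever $n\geq2^{C(\eps)k}$?
\end{ques}

Theorem~\ref{th:mult} shows that adding pages to a clique makes it nearly common. Lee and Noel~\cite{LN} found that taking disjoint copies can make an uncommon graph exactly common, their example being two copies of $K_3\sqcup K_2$. They conjectured that two disjoint copies of the \emph{paw}, a triangle with a pendant edge, also form a common graph. We close by observing that this fails, because in the paw the degree of a vertex can be played off against its triangle count.

\begin{prop}
The disjoint union of any positive number of paws is uncommon.
\end{prop}

\begin{proof}
Let $P$ be the paw. Split $[0,1]$ into two halves, and let $s:[0,1]\to\{-1,1\}$ have mean zero on each half. Put $a=1/20$ and $b=9/10$. Define a graphon $W$ by letting $2W(x,y)$ equal $1-a+bs(x)s(y)$ inside the first half, $1+a-bs(x)s(y)$ inside the second half, and $1$ between the halves. Replacing $W$ by $1-W$ exchanges the roles of the halves, so $t(P,W)=t(P,1-W)$.

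In $2W$, a point has degree $1\mp a/2$ and rooted triangle density
\[1+\frac{3a^2}4\mp\left(a+\frac{a^3-b^3}4\right),\]
where the upper signs apply in the first half. Averaging the product of these two quantities gives
\[16\,t(P,W)=1+\frac{5a^2}4+\frac{a^4}8-\frac{ab^3}8<0.999.\]
Thus, if $H$ consists of $m$ disjoint paws, then $t(H,W)+t(H,1-W)=2t(P,W)^m<2^{1-4m}$.
\end{proof}

\end{document}
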